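# Rational Tate classes over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milne proved that the abelian varieties over an algebraic closure of $\mathbb F_p$ carry at most one good theory of rational Tate classes. We prove that over every algebraically closed field of characteristic $p$ they carry exactly one. This provides a substitute for the Tate conjecture over function fields. The theory extends to all varieties with a reduction of abelian type at a given place, for example, to arbitrary deformations of Fermat hypersurfaces. The cases $l=p$ and $p=2$ are included.

**Contents.** 1. Preliminaries. 2. Discriminants. 3. Motivated numbers. 4. Good theories over an arbitrary field.

## Introduction

A theory of rational Tate classes attaches to each variety $X$ in some class a graded $\mathbb Q$-algebra $\mathcal R^*(X)$. It should be functorial, contain the divisor classes, and be a $\mathbb Q$-structure on the $l$-adic Tate classes for all $l$ at once. Milne (2009) introduced these theories over an algebraic closure $\mathbb F$ of $\mathbb F_p$. He proved uniqueness for "good" theories, and reduced their existence on abelian varieties to a rationality conjecture. That conjecture, and the Hodge conjecture for CM abelian varieties, have now been proved (OpenAI 2026a,b; see Milne 2026). So the good theory on abelian varieties over $\mathbb F$ exists and consists of the algebraic classes.

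Over larger fields a substitute for the algebraic classes is still needed. The Tate conjecture is known for divisors on abelian varieties, and for abelian fourfolds (Broe and Jiang 2026), but not in general. The $l$-adic monodromy groups are known to become isomorphic after extension of scalars (Chin 2004; D'Addezio 2020), but this does not put a $\mathbb Q$-structure on their invariants.

Let $k$ be an algebraically closed field containing $\mathbb F$. Let $\mathcal S_0$ be the class of varieties over $k$ whose components are products of abelian varieties and projective spaces. We call a theory *good* if it is good in Milne's sense and is stable under specialization (see 4.1).

**Theorem A.** *There is exactly one good theory of rational Tate classes on $\mathcal S_0$.*

Thus, on an abelian variety over a finitely generated field of characteristic $p$, the Tate classes for every $l$ are spanned by adèlic classes that become algebraic, with rational coefficients, on all closed fibres. This is an analogue of the theorem of Deligne (1982) on Hodge classes.

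The theory is not confined to abelian varieties. Say that a variety over $\mathbb F$ is of *abelian type* if its cohomology is spanned by images of the cohomology of abelian varieties under motivated correspondences. Fix a place $v$ of $k/\mathbb F$ with residue field $\mathbb F$. Let $\mathcal S_v$ be the class of varieties whose components are products $X'\times A$, where $A$ is any abelian variety and $X'$ has good reduction of abelian type at $v$.

**Theorem B.** *The good theory extends to a theory of rational Tate classes on $\mathcal S_v$. There is exactly one extension whose classes specialize to motivated classes.*

For example, $\mathcal S_v$ contains every hypersurface congruent at $v$ to a smooth Fermat hypersurface (by Shioda and Katsura 1979). There is also a consequence over $\mathbb F$ itself.

**Theorem C.** *Let $\mathcal X\to S$ be a smooth projective family, with $S$ smooth and geometrically connected over $\mathbb F_q$. Suppose that one fibre is of abelian type and that the arithmetic $\ell$-adic monodromy group is connected. Then, for a set of closed points $t$ of density one, the motivated classes on every power of $X_t$ are a $\mathbb Q$-structure on its $l$-adic Tate classes for all $l$.*

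The connectedness can always be achieved by passing to a finite étale cover of $S$.

We use the motivated classes of André (1996), and we deform them in the spirit of André (2006a). The difficulty, noted in Milne 2009, 3.13, is that their intersection numbers lie a priori in a ring larger than $\mathbb Q$. Sections 2 and 3 remove it. Section 4 shows that the fixed part of a family is motivated by a single fibre, possibly a singular one, and deduces the theorems.

We do not construct a theory on the class of all varieties, and we do not prove that rational Tate classes over $k$ are algebraic.

## Conventions

Varieties are smooth and projective, except for bases and total spaces of families. In §§1–3 the ground field is $\mathbb F$. The prime $\ell$ differs from $p$, while $l$ is arbitrary. We write $H_l$ for étale or crystalline cohomology, $E_l$ for its coefficient field, $H=\prod_lH_l$, and $\langle\,\cdot\,\rangle$ for the trace. Tate twists are usually omitted.

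We use freely the weak and hard Lefschetz theorems, the theory of weights, the independence of $l$ of characteristic polynomials of Frobenius, and the algebraicity of the Künneth projectors over $\mathbb F$ (Deligne 1980; Katz and Messing 1974). By cutting with hypersurfaces, one sees that a product of any $i$ ample classes on a $d$-fold is an isomorphism $H^{d-i}\to H^{d+i}$.

## 1 Preliminaries

### Motivated classes

**1.1.** An ample class $L$ on a $d$-fold $X$ defines an action of $\mathfrak{sl}_2$ on $H^*(X)$, with lowering operator $\Lambda$. Put $w=e^Le^{-\Lambda}e^L$. A class in $H^{2*}(X)$ is *motivated* if it is a $\mathbb Q$-linear combination of classes $u_*(w\beta)$, where $\beta$ is algebraic on a polarized variety $Y$ and $u$ is an algebraic correspondence from $Y$ to $X$. This is André's definition, made for all $l$ simultaneously.

Since $w_{X\times Y}=w_X\otimes w_Y$, the motivated classes form algebras. They contain the algebraic classes and are stable under pullback and pushforward. The operator $w\otimes w$ sends the correspondence $L$ to $wLw$, which is $\pm\Lambda$ in each degree. So $\Lambda$ and the inverses of the Lefschetz isomorphisms are motivated.

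Motivated classes are Tate classes. Hence those on a point form a subring
$$Q\subset\prod\nolimits_l\mathbb Q_l .$$
It contains the intersection numbers of motivated classes and the coefficients of the characteristic polynomials of motivated endomorphisms. Let $Q'$ be its image in $\prod_{\ell\ne p}\mathbb Q_\ell$.

**Lemma 1.2.** *The $\mathbb Q$-vector space $Q$ is spanned by $1$ and the numbers $c(\gamma)=\langle\gamma\cdot L^{2m-d}\gamma\rangle$, where $\gamma$ is an algebraic class of dimension $m$ on a connected polarized $d$-fold, $0<2m<d$, and $L\gamma=0$.*

*Proof.* Write an algebraic class of dimension $m$ as $\beta=\sum_jL^{d-m-j}\beta_j$, with $\beta_j$ primitive of degree $2j$. By polarization, $Q$ is spanned by the numbers $n_j=\langle L^{d-2j}\beta_j^2\rangle$. The number $n_0$ is rational, and those with $j<m$ also arise from $L\beta$. By induction it suffices to treat $n_m$, with $0<2m\le d$.

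On $X\times\mathbb P^m$, with hyperplane class $h$, the class $\gamma=\sum_i(-L)^i\beta\times h^{m-i}$ is killed by $L+h$. The $\beta_j$ generate orthogonal $\mathfrak{sl}_2$-modules. Hence $c(\gamma)=\sum r_jn_j$ with universal rational $r_j$, and $r_m=\binom{d-m}{m}^{-1}\neq0$. ∎

### Generic Frobenius elements

**Lemma 1.3.** *Let $U$ be smooth and geometrically connected over a finite field. Let $\mathcal V$ be a lisse $\mathbb Q_\ell$-sheaf of even rank whose geometric monodromy group contains $\mathrm{SO}(\mathcal V)$ or $\mathrm{Sp}(\mathcal V)$, and let $\mathcal W$ be geometrically constant. Then at some closed point every positive power of Frobenius has simple eigenvalues on $\mathcal V$, none of which occurs on $\mathcal W$.*

*Proof.* Ratios of eigenvalues have bounded degree over $\mathbb Q_\ell$, so it suffices to impose the condition on one fixed power. This defines an open, conjugation-invariant subset of $\pi_1(U)$, which meets the geometric fundamental group. Apply Chebotarev's theorem. ∎

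The hypothesis on monodromy holds for the vanishing cohomology of the smooth members of $|nL|$, $n\gg0$, on a connected variety of dimension at least two. The group is then the full symplectic group (Deligne 1980, 4.4.1) or the full orthogonal group (Katz 2004, 2.2.4).

### Fibre powers

**1.4.** Call a flat projective family $\mathcal T\to C$ of positive relative dimension over a smooth curve *simple* if $\mathcal T$ is smooth and each singular fibre is the reduced union of two smooth divisors $T'$, $T''$ meeting transversally. These divisors may be disconnected.

Let $\mathcal I_i$ be the pullback of the ideal of the $T'$ by the $i$th projection of the fibre power $\mathcal T^b_C$. Let $\mathcal T^{[b]}$ be the blow-up of $\prod_{i<j}(\mathcal I_i+\mathcal I_j)$ (cf. Gross and Schoen 1995).

Locally, $\mathcal T^b_C$ is smooth over $x_1y_1=\dots=x_by_b=t$. The blow-up of this model has one chart for each ordering of the $x_i$. For the standard ordering it is the affine space with
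$$x_i=z_0\cdots z_{i-1},\qquad y_i=z_i\cdots z_b,\qquad t=z_0\cdots z_b .$$
Thus $\mathcal T^{[b]}$ is smooth and has strictly semistable fibres. The symmetric group acts on it, and it maps to $\mathcal T^{[2]}$ for each pair of indices.

**1.5.** For a strictly semistable fibre $X_s=\bigcup D_i$, put
$$K^j(X_s)=\ker\Bigl(\bigoplus H_\ell^j(D_i)\to\bigoplus H_\ell^j(D_i\cap D_{i'})\Bigr).$$
This is the part of $H^j_\ell(X_s)$ of Frobenius weight $j$. So there is a map $\mathrm{sp}$ from $K^*(X_s)$ to the cohomology of the geometric generic fibre. It respects pullbacks, products and traces, where the trace on $X_s$ is the sum of the traces on the $D_i$.

## 2 Discriminants

In this section we discard the $p$-component unless it is mentioned.

### Orientations

**2.1.** A *motive* will mean the image of a motivated idempotent on cohomology of even degree, with dimension independent of $\ell$. It is *quadratic* if it has a motivated symmetric form $q$ with motivated inverse.

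A quadratic motive $M$ is *orientable* if $\det M$ contains a motivated class $\omega$ with $q(\omega,\omega)\in\mathbb Q^\times$. The square class $d(M)$ of this number is then the discriminant of every $M_\ell$. Scaling $q$ by a nonzero rational number does not affect orientability.

(a) If two of $M_1$, $M_2$, $M_1\perp M_2$ are orientable, so is the third. (Use exterior product and contraction.)

(b) Metabolic motives, and motives $M\perp M$, are orientable with $d=\pm1$. Indeed, their determinants have the form $\det A\otimes\det A^\vee$.

(c) Let $\Phi$ be a motivated isometry of $M$ with rational characteristic polynomial and no eigenvalue $\pm1$. Then $M$ is orientable, with $d(M)=\det(\Phi-\Phi^{-1})$. Indeed, $(\Phi-\Phi^{-1})q^{-1}$ is a motivated bivector, and we take its Pfaffian for $\omega$. The same identity computes the discriminant of a crystalline realization.

(d) If $(M,q)$ and $(M,q')$ are orientable, with discriminants $d$ and $d'$, then $\det(q^{-1}q')\in dd'\,Q'^{\times2}$. Indeed, the ratio of the two orientations lies in $Q'^\times$.

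**Theorem 2.2.** *If $Y$ has dimension $2m$, then $H^{2m}(Y)$ is orientable, and its discriminant $d(Y)$ has even order at $p$.*

The proof, by induction on $m$, occupies 2.3–2.8. The case $m=0$ is clear. For $m>0$ we may suppose that $Y$ is connected and, after blowing up a point, that $b_{2m}(Y)$ is even.

### A family of double covers

**2.3.** Let $L$ be a high power of a very ample line bundle. Choose $f_1\in H^0(L)$ with smooth zero locus $D$, and let $P\ne0$ be the vanishing part of $H^{2m-1}(D)$. By 1.3 we can arrange that all powers of Frobenius have simple eigenvalues on $P$, none occurring on $H^{2m-1}(Y)$. The Tate classes in $P\otimes P$ are then spanned by rational polynomials in Frobenius. These are algebraic and lie in $P\otimes P$ for all $\ell$.

Choose $f_2\in H^0(L^2)$ cutting out a smooth divisor $Z$ on $D$. The class of $Z$ is $2c_1(L)^2$, so by adjunction $\chi(Z)$ is even. Hence $b_{2m-2}(Z)$ is even.

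For $a\in\mathbb A=H^0(L)\oplus H^0(L^2)$, let $T_a$ be the double cover $z^2+a_1z+a_2=0$ of $Y$. Let $U\subset\mathbb A$ be the set where $T_a$ is smooth and $a_1\neq0$. The involution $z\mapsto-z-a_1$ fixes pointwise the divisor $2z+a_1=0$, which has class $L$. By Artin's vanishing theorem and duality, the anti-invariant cohomology $V$ is concentrated in degree $2m$. Thus $H^*(T_a)=H^*(Y)\oplus V$. Put $b=\dim V$.

For general $g\in U$, consider the pencil
$$t(z^2+g_1zy+g_2y^2)+y(f_1z+f_2y)=0$$
in $\mathbb P(\mathcal O\oplus L)$. Its fibre at $\infty$ is $T_g$. Near $t=0$ it is a simple family, with $T'=Y$, $T''=\mathrm{Bl}_ZY$ and double locus $D$.

The functions $z^2+a_1z+a_2$ realize, at each point, all 2-jets in which $z^2$ has coefficient $1$. So the covers with a singularity that is not ordinary quadratic have codimension at least two in $\mathbb A$. The line $g+t^{-1}f$ avoids them, and also avoids $a_1=0$.

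At an ordinary singular point the family has formal equation
$$x_0^2+\beta x_0+\gamma+\sum_{i=1}^mx_ix_{i+m}=0,$$
with $\beta,\gamma$ functions on the base (SGA 7, XV 1.3.2). Choose a Galois cover $C\to\mathbb P^1$, étale above $0$, that splits all these quadratic polynomials in $x_0$ and makes $\det V$ constant. This is possible by weak approximation, since the quadratic character $\det V$ is independent of $\ell$ and unramified at $0$.

Over $C$ the equation becomes $x_0(x_0+\epsilon s^j)+\sum x_ix_{i+m}=0$, with $s$ a uniformizer and $\epsilon$ a unit. Blowing up the singular point $j$ times resolves it. The new components form a chain, and the double loci are smooth quadrics of dimension $2m-1$. Colouring the components alternately, we obtain a simple family $\mathcal T\to C$. We write $0$ and $\infty$ also for chosen points of $C$ above $0$ and $\infty$.

**2.4.** For a singular fibre $T_s$, let
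$$\rho^j\colon H^j(T')\oplus H^j(T'')\to H^j(T'\cap T'')$$
be the difference of the restrictions. The map $\rho^{2m}$ has a motivated section. Above $0$, compose the Gysin isomorphism $H^{2m}(D)\to H^{2m+2}(Y)$ with $L\circ L^{-2}$. Elsewhere the target has a basis of algebraic classes, one for each quadric, and $m$th powers of ample classes on the new components give a triangular system of preimages.

So $K=\ker\rho^{2m}$ is a motivated summand. It contains $K^\perp$, because the two normal bundles of the double locus are dual. Let $V_s$ be the orthogonal complement of the pullback of $H^{2m}(Y)$ in $K/K^\perp$, and lift it to a summand of $K$. Then
$$H^{2m}(T')\perp H^{2m}(T'')\simeq \langle2\rangle H^{2m}(Y)\perp V_s\perp(\text{metabolic}).\tag{1}$$
For a smooth fibre, let $V_s$ be its anti-invariant cohomology.

Decompose the generic stalk $V$ by the weights of a Frobenius lift at $s$. By the weight spectral sequence (Rapoport and Zink 1982), $\mathrm{sp}$ identifies $V_s$ with the part of weight $2m$. The remaining parts $W_-$ and $W_+$ have weights $2m-1$ and $2m+1$. They are the cokernel of $\rho^{2m-1}$ and its dual, so they vanish unless $s$ lies above $0$.

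Above $0$, weak Lefschetz for $Z$ shows that the image of $\rho^{2m-1}$ is $H^{2m-1}(Y)$. Hence $P$ is killed by both Gysin maps and by $L$. Also $W_-\simeq P$, and the logarithm of monodromy is an isomorphism $N\colon W_+\to W_-$. By (1),
$$b\equiv b_{2m}(Y)+b_{2m-2}(Z)\equiv0\pmod 2 .$$

**2.5.** *The geometric monodromy group of $V$ on $U$ contains $\mathrm{SO}(V)$.*

We use Larsen's method (Katz 2004). For $x\in Y(\mathbb F_q)$, let $1+\epsilon_x$ be the number of rational points of $T_a$ above $x$. As functions of $a\in\mathbb A(\mathbb F_q)$, the $\epsilon_x$ have mean zero and absolute value at most one, and any four are independent. So the mean of $(\sum\epsilon_x)^4$ is at most $3|Y(\mathbb F_q)|^2$.

On $U$, the sum $\sum\epsilon_x$ is the trace of Frobenius on $V$. The trace formula and Deligne's estimates therefore show that the geometric invariants in $V^{\otimes4}$ have dimension at most three. So $\bigwedge^2V=\mathfrak{so}(V)$ is irreducible. The Lie algebra of the monodromy group is a submodule containing $N\neq0$, which proves the claim.

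By 1.3 we may now choose $g$ so that 2.1(c) applies to a normalized Frobenius on $V_\infty$. Let $\omega_\infty$ be the resulting orientation, and let $r\in\mathbb Q^\times$ be its norm.

### Transport of the orientation

Put $\mathcal X=\mathcal T^{[b]}$ and $n=2mb$. Regard $\det V\subset V^{\otimes b}$ as part of $H^n$ of the generic fibre.

**Lemma 2.6.** *For every $s\in C$ there is a motivated map $\sigma_s\colon\det V_s\to K^n(X_s)$ such that $\mathrm{sp}\circ\sigma_s$ is an isomorphism onto $\det V$ that multiplies the form by a nonzero rational number.*

*Proof.* If $s$ is not above $0$, multiply the pullbacks of $V_s$ by the $b$ projections.

Let $s$ be above $0$. The fibre of $\mathcal T^{[2]}$ has four components. They are $T'\times T''$, $T''\times T'$, and the blow-ups $B'$, $B''$ of $T'\times T'$, $T''\times T''$ along $D\times D$. The last two meet in their exceptional divisor $E$.

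For $\alpha\in P\otimes P$, pull $\alpha$ back to $E$ and push it into each of $B'$ and $B''$. Take zero on the other two components, and call the result $\sigma(\alpha)$. Its two restrictions to $E$ agree, because the two normal classes of $E$ differ by $L\otimes1+1\otimes L$, which kills $\alpha$. Its restrictions to the other double loci vanish, because the Gysin maps kill $P$. So $\sigma(\alpha)\in K^{4m}$. We have $\langle\sigma(\alpha)\sigma(\alpha')\rangle=-2\langle\alpha\alpha'\rangle$. Since $E$ is a $\mathbb P^1$-bundle over $D\times D$, the class $\sigma(\alpha)$ is orthogonal to $K^*(T_s)\otimes K^*(T_s)$.

The class $\mathrm{sp}\,\sigma(\alpha)$ has weight $4m$ and is killed by $N$. By the orthogonality, it lies in the kernel of $N$ on $W_+\otimes W_-\oplus W_-\otimes W_+$. This kernel is
$$J=(N\otimes1-1\otimes N)(W_+\otimes W_+).$$
As $\mathrm{sp}\circ\sigma$ is injective, counting dimensions shows that it is a Frobenius-equivariant isomorphism $P\otimes P\to J$.

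The space $W_+\otimes W_+\simeq P\otimes P$ contains a nondegenerate symmetric Tate class, given by the difference of Frobenius and its adjoint. Its image in $J$ is a nondegenerate bivector on $W=W_+\oplus W_-$. Put $e=\dim P$. By Zariski density there is an *algebraic* $\alpha$ such that
$$\nu=\mathrm{Alt}\bigl((\mathrm{sp}\,\sigma(\alpha))^{\otimes e}\bigr)\in\det W$$
is nonzero for one $\ell$. The norm of $\nu$ is a sum of intersection numbers of algebraic cycles on the components of the fibre of $\mathcal T^{[2e]}$. It is therefore a nonzero rational number independent of $\ell$.

For $\omega\in\det V_s\subset V_s^{\otimes(b-2e)}$, put $\sigma_s(\omega)=\mathrm{Alt}(\omega\times\sigma(\alpha)^{\times e})$, using the maps in 1.4. ∎

**2.7.** *The motive $V_0$ is orientable.*

Extend $\omega_\infty$ to a constant section $\omega$ of $\det V$. Define $\omega_s\in\det V_s$ by $\mathrm{sp}\,\sigma_s(\omega_s)=\omega$. Each $\omega_s$ has rational norm, and we must show that $\omega_0$ is motivated.

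The classes $\sigma_s(\omega_s)$ form a global section, of weight $n$, of the $n$th direct image sheaf $R^n$ on $C$. It lifts to some $x\in H^n(\mathcal X)$, because the obstruction lies in $H^2(C,R^{n-1})$, which has weight $n+1$.

On the generic fibre, let $\tau_j$ be the involution of the $j$th factor, and put $\varepsilon=\prod_j(1-\tau_j)/2$. All our blow-ups had vertical centres. So $\mathcal X$ has an ample class $\eta$ that is generically a combination of the pullbacks $L_j$ of $L$. Since $\tau_j$ fixes pointwise a divisor of class $L_j$, the correspondence $\eta\circ\varepsilon$ is rationally equivalent to zero on the generic fibre.

Let $\bar\varepsilon$ be the closure of $\varepsilon$ in $\mathcal X\times_C\mathcal X$. By the localization sequence for Chow groups, $\eta\circ\bar\varepsilon$ is supported over a finite set $\Delta\subset C$, which we take to contain $0$ and $\infty$. Hence
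$$\bar\varepsilon(x)=\sum_{s\in\Delta}x_s,\qquad x_s=\eta^{-1}\theta_s\sigma_s(\omega_s),$$
where $\theta_s$ is an algebraic correspondence from the components of $X_s$ to $\mathcal X$. Here $\eta\colon H^n(\mathcal X)\to H^{n+2}(\mathcal X)$ is the Lefschetz isomorphism.

Let $c_sr$ be the pairing of $x_s$ with $\omega$ on the generic fibre. As $\varepsilon\omega=\omega$, we have $\sum c_s=1$. The pairing can be computed on any fibre $X_t$, as that of $x_s|X_t$ with $\sigma_t(\omega_t)$. So there is a motivated pairing $\det V_s\otimes\det V_t\to\mathbf 1$ with value $c_sr$ at $(\omega_s,\omega_t)$.

Since the norms are rational, the maps $\omega_s\mapsto c_s\omega_t$ and $\omega_t\mapsto c_s\omega_s$ are motivated. Taking $t=s$ shows that $c_s\in Q'$. Passing from $\infty$ to $s$ to $0$ shows that $c_s^2\omega_0$ is motivated. The $c_s^2$ generate the unit ideal of $Q'$, so $\omega_0$ is motivated.

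**2.8.** For $s=0$, the left side of (1) is
$$H^{2m}(Y)\perp H^{2m}(Y)\perp\langle-1\rangle H^{2m-2}(Z).$$
It is orientable by 2.1(b) and induction. So $H^{2m}(Y)$ is orientable by 2.7. Since $W$ is hyperbolic, $d(Y)=\pm r\,d(Z)$.

The crystalline discriminants of $Y$ and $T_g$ have even order, by Poincaré duality modulo torsion. By 2.1(c), their ratio is $r$ up to a square. So $\mathrm{ord}_p\,r$ is even, and Theorem 2.2 follows. ∎

### Lefschetz determinants

Let $\Sigma$ be the group of $u\in Q^\times$ for which there is an $r\in\mathbb Q^\times$ such that $u/r$ is a square in $Q'$ and $\mathrm{ord}_p(u_p/r)$ is even.

**Corollary 2.9.** (a) *For ample classes $\eta,\eta'$ on a connected $d$-fold $X$, the number $\det(\eta^{-1}\eta'\mid H^{d-1}(X))$ lies in $\Sigma$.*

(b) *Every motivated class is $\ell$-integral for almost all $\ell$.*

*Proof.* (a) The case $d=1$ is clear. If $d$ is even, the forms $\langle\eta xy\rangle$ and $\langle\eta'xy\rangle$ are alternating. The characteristic polynomial of $\eta^{-1}\eta'$ is then the square of a monic polynomial. The coefficients of the latter lie in $Q$, as one sees by solving for them successively.

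Let $d=2m+1\ge3$. Blowing up a point, and subtracting the same small multiple of the exceptional divisor from $\eta$ and $\eta'$, does not change the determinant. So we may suppose that $b_{2m}(X)$ is even.

Take $T\in|n\eta|$ with $n$ large and sufficiently divisible. Then $\chi(T)$ is even, so the vanishing cohomology $V$ has even rank. By 1.3, choose $T$ so that the normalized Frobenius on $V$ has no eigenvalue $\pm1$ and none in common with $H^{2m}(X)$. Now $H^{2m}(T)=H^{2m}(X)\perp V$, where the first summand has the form $n\langle\eta xy\rangle$. By 2.1 and 2.2 this form is orientable. Its rational and crystalline discriminants both have order at $p$ congruent to $\mathrm{ord}_p\,d(V)$ modulo $2$. The same holds for $\eta'$, and we apply 2.1(d).

(b) We follow Gabber (1983). With $T$ as above, the projector onto $H^{2m}(X)$ is a rational polynomial in Frobenius, so it is $\ell$-integral for almost all $\ell$. Modulo torsion, $H^{2m}(X,\mathbb Z_\ell)$ is saturated in the unimodular lattice $H^{2m}(T,\mathbb Z_\ell)$ (Deligne 1980, 4.1.6). It is therefore unimodular for almost all $\ell$. By weak Lefschetz, every inverse Lefschetz map in even degree is integral for almost all $\ell$. ∎

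## 3 Motivated numbers

We show that $1+a^2\in\Sigma$ for every $a\in Q$, and deduce that $Q=\mathbb Q$.

### Lefschetz modules

**3.1.** Let $\mathcal K$ be a nonempty open convex cone in a finite-dimensional $\mathbb Q$-vector space $\mathsf N$. A *Lefschetz module* is a family $M=(M_l)$ of finite-dimensional graded modules over $E_l\otimes\mathrm{Sym}\,\mathsf N$, with $\mathsf N$ in degree two, such that $\eta^i\colon M^{-i}\to M^i$ is bijective for all $\eta\in\mathcal K$ and $i\geq0$. For each $l$ these form an abelian category of finite length. We write $[M]$ for the class of $M$ in the product of the Grothendieck groups.

Let $X$ be connected, with a linear map $\mathsf N\to\mathrm{NS}(X)_{\mathbb Q}$ sending $\mathcal K$ to ample classes. Then $H^*(X)$, with its grading centred at zero, is a Lefschetz module. We call $M$ *geometric* if $[M]$ is an integer combination of classes of such modules.

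**Lemma 3.2.** (a) *Geometric modules are stable under tensor products and under pullback by linear maps of cones.*

(b) *If $M$ is geometric and $\eta\in\mathcal K$, then $M/\ker\eta$, recentred, is geometric.*

(c) *Let $S^\pm M$ be the eigenspaces of the graded symmetry of $M\otimes M$. Let $\mathsf N$ act on an ordinary elliptic curve $A$ through a linear form positive on $\mathcal K$. If $M$ is geometric, so are $S^\pm M\otimes H^*(A)$.*

*Proof.* Part (a) is clear.

(b) The modules on which every product of $i$ elements of $\mathcal K$ is bijective in degree $-i$ form a Serre subcategory. It contains the geometric modules. On it, $M\mapsto M/\ker\eta$ takes values in Lefschetz modules, and is exact by the semisimplicity of $\mathfrak{sl}_2$. For a smooth $T\in|n\eta|$, the module $H^*(X)/\ker\eta$ embeds in $H^*(T)$, and the quotient is a sum of copies of the cohomology of a point.

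(c) Divide $X\times X\times A$ by the free involution that interchanges the copies of $X$ and translates $A$ by a point of order two. The cohomology of the quotient is isomorphic to one of the modules $S^\pm H^*(X)\otimes H^*(A)$, according to the parity of $\dim X$. The other is geometric by subtraction. The general case follows from (a) and the formula
$$[S^\pm M]=[S^\pm M']+[M'\otimes M'']+[S^\pm M'']$$
for an extension $M$ of $M''$ by $M'$. ∎

### Positive numbers

**3.3.** Consider the geometric modules whose lowest nonzero piece is $M^{-1}$ and has dimension one. Let $\Pi$ be the set of all scalars $\eta^{-1}\eta'|M^{-1}$, with $\eta,\eta'\in\mathcal K$, that arise from them. Then $\mathbb Q_{>0}\subset\Pi\subset\Sigma$, by 2.9(a).

*The set $\Pi$ is stable under sums and quotients.* Let $u_i=\eta_i^{-1}\eta_i'$ arise from $M_i$. Apply 3.2(b) to $M_1\otimes M_2$ and $(\eta_1,\eta_2)\in\mathcal K_1\times\mathcal K_2$. On the lowest piece of the result, $(\xi_1,\xi_2)$ acts as $\eta_1^{-1}\xi_1+\eta_2^{-1}\xi_2$ in suitable bases. The classes
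$$\tfrac12(\eta_1,\eta_2),\qquad(\eta_1',\eta_2'),\qquad(\eta_1'-\epsilon\eta_1,\epsilon\eta_2),\qquad(\epsilon\eta_1,\eta_2'-\epsilon\eta_2)$$
lie in the cone for small $\epsilon>0$. They act as $1$, $u_1+u_2$, $u_1$ and $u_2$, which proves the claim.

Now suppose that a geometric module has lowest piece $M^{-n}$ of dimension one. Then the ratio of any two products of $n$ elements of $\mathcal K$ on it lies in $\Pi$. To see this, change one factor at a time and use 3.2(b).

**Proposition 3.4.** *For every $a\in Q$, we have $t\pm a\in\Pi$ for all large rational $t$.*

*Proof.* The elements with this property form a $\mathbb Q$-vector space containing $1$. So it suffices to treat $c=c(\gamma)$, with $(X,L,\gamma)$ as in 1.2. As in Bloch and Gieseker (1971), we apply hard Lefschetz to projective bundles.

*Step 1: two varieties.* Let $Y$ be a smooth quadric of dimension $2m$, with hyperplane class $h$, and let $\theta$ be the difference of its two rulings. On $Z=X\times Y$ put $D=L+h$ and $\Gamma=\gamma\times\theta$. The class $\Gamma$ has dimension $2m$ and codimension $d$, and $D\Gamma=\Gamma^2=0$.

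A nonzero multiple of $\Gamma$ is the Chern character of an element of $K_0(Z)$. Any such element has the form $[E]-r[\mathcal O(-jD)]$, and twisting does not change $\Gamma$. So there are bundles $E_\pm$, of a common rank $r\geq2$, with Segre classes $1\pm\kappa\Gamma$ for some $\kappa\in\mathbb Q^\times$. Put
$$P=\mathbb P(E_+)\times_Z\mathbb P(E_-),\qquad P_0=Z\times\mathbb P^{r-1}\times\mathbb P^{r-1}.$$
Let $\mathsf N$ have as basis $D$ and the tautological classes $\xi_\pm$. Let $\mathcal K$ consist of the classes that are ample on both $P$ and $P_0$. It contains $\eta_0=sD+\xi_++\xi_-$ for large $s$. For $z\in H^*(Z)$ and $f\in\mathrm{Sym}\,\mathsf N$,
$$\langle zf\rangle_P=\langle zf\rangle_{P_0}+\phi(f)\langle z\Gamma\rangle_Z.\tag{2}$$
Here $\phi(f)/\kappa$ is the coefficient of $\xi_+^{r-1+d}\xi_-^{r-1}$ in $f$ minus that of $\xi_+^{r-1}\xi_-^{r-1+d}$.

*Step 2: their difference.* Put $e=d+2r-3$, and let $M$ and $M_0$ be the quotients of $H^*(P)$ and $H^*(P_0)$ by $\ker\eta_0^e$. They are geometric, have middle cohomological degree $2m+1$, and carry the perfect pairings $\langle xy\eta_0^e\rangle$.

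Let $\mathsf P^i$ be the primitive part of $H^i(Z)$. The free module $\bigoplus_{i\le2m}\mathsf P^i\otimes\mathrm{Sym}\,\mathsf N$ maps onto $M$ outside the middle degree. Its quotient by the radical of the induced pairing therefore differs from $M$ only by composition factors in the middle degree. The same is true for $M_0$.

By (2), the summands for different $i$ are orthogonal for both pairings, and the pairings agree for $i<2m$. The summand $i=2m$ contributes a module in centred degrees $\pm1$. For $x,y\in\mathsf P^{2m}$ we have
$$\langle\eta xy\,\eta_0^e\rangle_P=\lambda(\eta)\,q(x,y)+\mu(\eta)\langle xy\Gamma\rangle,\qquad q(x,y)=\langle xyD^d\rangle,$$
and on $P_0$ the second term is absent. Here $\lambda$ is a rational linear form positive on $\mathcal K$, and $\mu(\eta)=\phi(\eta\eta_0^e)$. By symmetry $\mu(\eta_0)=0$, while
$$\mu(\xi_+)=\kappa\left(\tbinom e{r-1}-\tbinom e{r-2}\right)\ne0 .$$

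Define an endomorphism $u$ of $\mathsf P^{2m}$ by $q(ux,y)=\langle xy\Gamma\rangle$. Since $h\theta=0$, we have
$$\langle xy\Gamma\rangle=\alpha(x)\beta(y)+\alpha(y)\beta(x),$$
where $\alpha$ and $\beta$ are the pairings with $\gamma\times\mathrm{pt}$ and $\mathrm{pt}\times\theta$. For $q$, these are represented by nonzero rational multiples of $L^{2m-d}\gamma\otimes1$ and $1\otimes\theta$. The two classes are primitive and orthogonal, with norms in $\mathbb Q^\times c$ and $\mathbb Q^\times$. So the characteristic polynomial of $u$ is a power of $T$ times $T^2-c'$, with $c'\in\mathbb Q^\times c$.

Let $M_c$ be the module that is $E_l[T]/(T^2-c')$ in degrees $-1$ and $1$, with $\eta$ acting as $\lambda(\eta)+\mu(\eta)T$. Let $\mathsf N$ act on $\mathbb P^1$ through $\lambda$. We have shown that
$$[M]-[M_0]=[M_c]-2[H^*(\mathbb P^1)]$$
up to factors in the middle degree. These cancel, because $\dim M=\dim M_0$. Hence $M_c$ is geometric.

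*Step 3: a module with lowest piece of dimension one.* By 3.2(c), $\bigwedge^2M_c\otimes H^*(A)$ is geometric, where $\mathsf N$ acts on $A$ through $\lambda$. Its lowest piece has degree $-3$ and dimension one. For $\lambda(\eta)=\lambda(\eta')=1$, the product $\eta\eta'\eta_0$ acts on it as
$$2\lambda(\eta_0)\bigl(3-c'\mu(\eta)\mu(\eta')\bigr).$$
Near $\eta_0/\lambda(\eta_0)$, the form $\mu$ takes all small rational values on the hyperplane $\lambda=1$. By 3.3, $1\pm\epsilon c\in\Pi$ for some rational $\epsilon>0$. ∎

**Corollary 3.5.** *For every $a\in Q$, we have $1+a^2\in\Pi$.*

*Proof.* Choose $t>0$ with $t\pm a\in\Pi$, and an integer $n>t^2+1$. The expansion in Bernstein polynomials
$$1+a^2=\sum_{i=0}^n\binom ni\left(1+t^2\,\frac{(2i-n)^2-n}{n(n-1)}\right)\frac{(t+a)^i(t-a)^{n-i}}{(2t)^n}$$
has positive rational coefficients. ∎

### Rationality

**Theorem 3.6.** *The ring $Q$ equals $\mathbb Q$.*

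*Proof.* We use the following remark twice. If $\mathrm{ord}_l(t+a_l)\equiv\mathrm{ord}_l(t)\pmod 2$ for all large rational $t$, then $a_l=0$. (Otherwise take $\mathrm{ord}_l\,t=\mathrm{ord}_l\,a_l+1$.)

Suppose that $a\in Q$ maps to zero in $Q'$. For large $t$ we have $t+a\in\Sigma$, and the associated rational number is $t$ up to a square. By the remark, $a_p=0$. Thus $Q\simeq Q'$, and $\Pi\subset\mathbb Q^\times Q^{\times2}$.

Let $\mathbb T$ be the torus of elements of norm one in $\mathbb Q(i)$. Let $\Omega$ be the set of $z\in\mathbb T(Q)$ such that $z-1$ is a unit in $Q\otimes\mathbb Q(i)$. These are exactly the elements $z=(a+i)/(a-i)$ with $a\in Q$. We claim that
$$\Omega\subset\mathbb T(\mathbb Q)\cdot\{z^2\mid z\in\Omega\}.\tag{3}$$

Write $1+a^2=ry^2$ with $r\in\mathbb Q^\times$ and $y\in Q^\times$. Then $r$ is a norm from $\mathbb Q(i)$ at every finite place. By Hilbert reciprocity and Hasse's theorem, $r=\rho\bar\rho$ with $\rho\in\mathbb Q(i)$. The element $z_1=(a+i)/\rho y$ lies in $\mathbb T(Q)$, and $z=z_1^2\rho/\bar\rho$.

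As $\mathbb T(\mathbb Q)$ is dense in the circle, there is a $\zeta\in\mathbb T(\mathbb Q)$ such that $\zeta^2\rho/\bar\rho=(t+i)/(t-i)$ with $t$ large. Since $t-a$ is a unit, so is $z_1^2-\zeta^2$. Hence $z_1/\zeta\in\Omega$, which proves (3).

By 2.9(b), $\mathbb T(Q)\subset\mathbb T(\mathbb A_f)$. Let $U_l$ be the group of units of norm one in $\mathbb Z_l\otimes\mathbb Z[i]$. Because $\mathbb Z[i]$ is principal,
$$\mathbb T(\mathbb A_f)/\mathbb T(\mathbb Q)=\Bigl(\prod\nolimits_l U_l\Bigr)\big/\mu_4 .$$
By (3), the image of $z$ in the pro-2 group $U_2/\mu_4$ is a $2^n$th power for every $n$, so it is trivial. Therefore $a_2\in\mathbb Q$ for every $a\in Q$.

It remains to show that $a_2=0$ implies $a=0$. For large $t$ write $t+a=ry^2$. Then $t=ry_2^2$ with $y_2\in\mathbb Q$. So $(t+a_l)/t$ is a square for every $l$, and the remark applies. ∎

## 4 Good theories over an arbitrary field

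We now work over $k$, and fix a prime $\ell\neq p$.

### Definition

A *model* of $X$ is a smooth projective family $f\colon\mathcal X\to S$, with $S$ smooth and geometrically connected over some $\mathbb F_q$, together with a $k$-point above the generic point of $S$ whose fibre is $X$. An *$l$-adic Tate class* is a class coming from a global section of $R^{2r}f_*\mathbb Q_l(r)$ on some model. For $l=p$ this means a horizontal, Frobenius-invariant section of the corresponding convergent $F$-isocrystal. These classes form a $\mathbb Q_l$-algebra $\mathcal T_l^*(X)$. The value of such a section at a closed point is called a *specialization* of the class.

**Definition 4.1.** A *theory of rational Tate classes* on a class of varieties is a family of graded $\mathbb Q$-subalgebras $\mathcal R^*(X)$ of the adèlic cohomology such that:

- (R1) it is stable under pullback and pushforward;
- (R2) it contains the divisor classes;
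- (R4) $\mathcal R^*(X)\otimes\mathbb Q_l\to\mathcal T^*_l(X)$ is an isomorphism for every $l$.

A theory on $\mathcal S_0$ is *good* if, moreover:

- (R3) it contains the reductions of the Hodge classes on CM abelian varieties over $\mathbb Q^{\mathrm{al}}$;
- (R5) each of its classes is defined on a model, and the specializations of the class again belong to the theory.

For $k=\mathbb F$ these are the definitions of Milne 2009, 2.1 and 3.1, and (R5) is vacuous.

We use two facts about $\mathcal S_0$ over $\mathbb F$. There is at most one good theory (ibid., 3.3). The algebraic classes form one, by the Hodge conjecture for CM abelian varieties (OpenAI 2026b) and Milne 2009, 3.2 and 3.4. Our proof of (R4) needs only the weaker fact that Tate classes on abelian varieties over $\mathbb F$ are spanned by motivated classes (André 2006b; Milne 2009, 3.13).

**4.2.** For any $X$ over $k$, let $\mathcal R^*(X)$ be the $\mathbb Q$-span of the classes $u_*(z)$. Here $z$ is a motivated class on a variety $Y$ over $\mathbb F$, and $u$ is an algebraic correspondence from $Y_k$ to $X$. These are Tate classes, and they are adèlic by 2.9(b). They form algebras that contain the algebraic classes and satisfy (R1).

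Their specializations are motivated. To see this at a given point of a model, choose a proper surjection $S'\to S$, with $S'$ smooth, over whose function field $u$ is defined (de Jong 1996). Then restrict the closure of $u$ to a fibre. It follows from 3.6 that the product pairings on $\mathcal R^*(X)$ take values in $\mathbb Q$.

Our task is to prove (R4). For a given model, let $I\subset H_\ell^*(X)$ be the part fixed by the geometric fundamental group. The geometric monodromy is semisimple (Deligne 1980, 3.4.13), so the Poincaré pairing on $I$ is nondegenerate.

**Proposition 4.3.** *Let $X$ be connected of dimension $d$. Suppose that Frobenius acts semisimply on $I$ for every model, and that $\mathcal R^*(X)$ spans $\mathcal T^*_\ell(X)$. Then (R4) holds for $X$, and the pairings on $\mathcal R^*(X)$ are nondegenerate. Moreover, an element of $\prod_l\mathcal T^r_l(X)$ lies in $\mathcal R^r(X)$ if it pairs rationally with $\mathcal R^{d-r}(X)$.*

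*Proof* (following Tate 1994, §2, and Milne 2009, 1.7). Fix a model. Consider the multiplicity of $1$ as an eigenvalue of Frobenius on the geometrically constant part of $R^{2r}f_*\mathbb Q_l(r)$. By the trace formula, duality and weights, it is the order of the pole at $q^{-\dim S}$ of the $L$-function of the dual sheaf. So it is independent of $l$.

This includes $l=p$, with overconvergent sections. Indeed, the $F$-isocrystal is overconvergent (Lazda 2016), its Frobenius-invariant horizontal sections are overconvergent (Kedlaya 2004), and the theory of weights applies (Kedlaya 2006). By semisimplicity at $\ell$, we obtain $\dim\mathcal T_l^r(X)\le\dim\mathcal T_\ell^r(X)$ for all $l$ and $r$.

Choose $x_i\in\mathcal R^r(X)$ and $y_i\in\mathcal R^{d-r}(X)$ giving bases of the $\ell$-adic Tate classes. The matrix $(\langle x_iy_j\rangle)$ is rational, and it is invertible by semisimplicity. So the $x_i$ give a basis of $\mathcal T^r_l(X)$ for every $l$. A class that pairs rationally with the $y_j$ has rational coordinates, independent of $l$, in this basis. All the assertions follow. ∎

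### The fixed part

**Lemma 4.4.** *Let $Y$ be a connected variety over $\mathbb F$, and let $\xi$ be the pullback of an ample class by a morphism from $Y$ to a projective scheme. For each $e\geq 0$ there is a motivated correspondence $\Theta$ such that $\xi^e\Theta\xi^e=\xi^e$ on $H^*_\ell(Y)$.*

*Proof.* Let $\eta$ be ample on $Y$. We use the decomposition theorem and the relative and absolute hard Lefschetz theorems (Beilinson et al. 1982, 5.4.5, 5.4.10). They give a bigrading $H^*_\ell(Y)=\bigoplus H^{a,b}$ with the following properties. The operator $\xi$ has bidegree $(0,2)$ and satisfies hard Lefschetz in $b$. We have $\eta=\sum_{j\le2}\eta_j$, with $\eta_j$ of bidegree $(j,2-j)$, and $\eta_2$ satisfies hard Lefschetz in $a$. So $\xi$ and $\eta_2$ define commuting actions of $\mathfrak{sl}_2$.

For $\tau\in\mathbb Q^\times$, let $w_\tau$ be the operator 1.1 for the ample class $\tau^2\eta+\xi$. Conjugation by $\tau^{-a}$ fixes $\xi$ and changes this class to $\eta_2+\xi+O(\tau)$. The conjugate of $w_\tau$ is thus a rational function of $\tau$, regular at $0$. Its value at $0$ sends $\operatorname{im}\xi^e$ to $\operatorname{im}\Lambda_\xi^e$, which is a complement of $\ker\xi^e$.

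Hence, for almost all $\tau$, the motivated endomorphism $G=w_\tau\xi^e$ has complementary kernel and image. Its characteristic polynomial is rational, by 3.6. So $G\,F(G)\,G=G$ for some $F\in\mathbb Q[T]$. Take $\Theta=F(G)w_\tau$. ∎

**4.5.** Let $f\colon\mathcal X\to S$ be a model of a connected variety, regarded over $\mathbb F$, and put $e=\dim S$. Compactify it to $\bar{\mathcal X}\to\bar S$, and choose a smooth projective alteration $\pi\colon Y\to\bar{\mathcal X}$. For $s\in S(\mathbb F)$, define $u_s\colon H^*_\ell(Y)\to H^*_\ell(X_s)$ by restricting to $\pi^{-1}(\mathcal X)$, pushing forward to $\mathcal X$, and restricting to $X_s$. This is the specialization of an algebraic correspondence $u$ from $Y_k$ to $X$, and its image lies in $I$.

Let $\xi$ be the pullback to $Y$ of an ample class of degree $\delta$ on $\bar S$, and let $\Theta$ be as in 4.4. We claim that
$$u_s\,\Theta\,u_s^t=\frac{\deg\pi}{\delta}\quad\text{on }I.\tag{4}$$

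A class $y\in I$ of degree $i$ extends to a class of weight $i$ on $\mathcal X$, because the Leray spectral sequence degenerates. By weights, the pullback of this class extends to some $\tilde y\in H^i_\ell(Y)$. We have $u_s\tilde y=(\deg\pi)y$, and the projection formula gives $\xi^e\tilde y=\delta\,u_s^ty$. So for $x,y\in I$,
$$\langle u_s\Theta u_s^tx\cdot y\rangle=\delta^{-2}\langle\Theta\xi^e\tilde x\cdot\xi^e\tilde y\rangle=\delta^{-2}\langle\xi^e\tilde x\cdot\tilde y\rangle=\delta^{-1}(\deg\pi)\langle xy\rangle .$$
This proves (4), since the pairing on $I$ is nondegenerate.

Call a subspace of the $\ell$-adic cohomology of a variety over $\mathbb F$ *abelian* if it is contained in the sum of the images of motivated correspondences from abelian varieties. Thus a variety is of abelian type when all its cohomology is abelian.

**Proposition 4.6.** *Let $X$ be connected. Suppose that, for a cofinal set of models, $I$ is abelian in some $H^*_\ell(X_s)$. Then the hypotheses of 4.3 hold.*

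*Proof.* Frobenius acts semisimply on the cohomology of abelian varieties, and hence on $I$. A Tate class in $I$ is therefore a sum of images of Tate classes on abelian varieties. So it is a $\mathbb Q_\ell$-linear combination of motivated classes $x_j$ on $X_s$. By (4), it lies in the span of the specializations of the classes $u_*(\Theta u_s^tx_j)\in\mathcal R^*(X)$. Specialization is injective, which gives the result. ∎

This already proves (R4) on $\mathcal S_0$. For $\mathcal S_v$ we must allow the abelian factor to degenerate at $v$.

**Lemma 4.7.** *Let $\mathcal Z\to C$ be a flat projective family with connected fibres over a smooth curve over $\mathbb F$, with $\mathcal Z$ smooth. Suppose that one fibre is reduced and has smooth components $D_i$ of abelian type. Then the fixed part of the cohomology of a smooth fibre $Z_s$ is abelian.*

*Proof.* In 4.5, take $Y$ to be an alteration of a compactification of $\mathcal Z$. Define $u_i\colon H_\ell^*(Y)\to H_\ell^*(D_i)$ in the same way as $u_s$. A class on $\mathcal Z$ has the same trace on all fibres, so $u_s^tu_s=\sum u_i^tu_i$. By (4), $I$ is the image of
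$$u_s\Theta u_s^tu_s=\sum\nolimits_i(u_s\Theta u_i^t)\,u_i .$$
It is therefore contained in the sum of the images of the $H^*_\ell(D_i)$ under motivated correspondences. ∎

**Lemma 4.8.** *If $\mathcal T\to C$ is a simple family of curves, then the components of the fibres of $\mathcal T^{[g]}$ are of abelian type.*

*Proof.* Stratify $T_s^g$ by products of nodes and smooth parts of components. Near a stratum, $\mathcal I_i+\mathcal I_j$ is invertible unless both the $i$th and the $j$th factors are nodes. So the inverse image of the stratum is its product with a union of torus orbits. Thus each component $D$ has a filtration by closed subsets whose successive differences $U$ are open subsets of products $P$ of smooth projective curves.

The part of lowest weight in the Borel–Moore homology of $U$ is a quotient of $H_*(P)$. The closure of the graph of $U\to D$ lifts this quotient map to the closure of $U$. By the localization sequences, the resulting algebraic correspondences from the various $P$ span $H_\ell^*(D)$. ∎

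### The main theorems

**Theorem 4.9.** *Every connected $X\in\mathcal S_v$ satisfies the hypotheses, and hence the conclusions, of 4.3.*

*Proof.* Write $X=X'\times A$. If $g=\dim A>0$, there are a curve $\Gamma$ and a generically finite surjection $\Gamma^g\to A$. Pushforward along it is surjective on fixed parts. So it suffices to verify the hypothesis of 4.6 for $X'\times\Gamma^g$.

The model of $X'$ over the valuation ring of $v$ descends to a finitely generated subring. We obtain a smooth projective family $\mathcal X'\to S_0$, with $S_0$ integral, whose fibre at some closed point $s_0$ is of abelian type. The models $S$ that dominate $S_0$, and over which $\Gamma$ extends, are cofinal. If $\dim S=0$ there is nothing to prove.

Otherwise, compactify $S$ over $S_0$, and choose a curve that meets $S$ and passes through a point above $s_0$. This gives a smooth pointed curve $(C,c)\to(S_0,s_0)$ whose restriction to $C\smallsetminus c$ lifts to $S$.

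After a finite base change, $\Gamma$ has a regThe paper breaks off in the proof of Theorem 4.9; it continues from the start of that last sentence.

After a finite base change, $\Gamma$ has a regular semistable model at $c$. Make a further ramified quadratic base change and blow up the nodes. The dual graph becomes bipartite, so we obtain a simple family $\mathcal T\to C$.

The family $\mathcal Z=\mathcal X'\times_{S_0}\mathcal T^{[g]}$ has smooth total space. By 4.8, the components of its fibre at $c$ are of abelian type. By 4.7, its fixed part is abelian. This contains the fixed part over $S$, which is therefore abelian too. ∎

*Proof of Theorems A and B.* By 4.2 and 4.9, $\mathcal R$ is a theory of rational Tate classes on $\mathcal S_v$ whose classes specialize to motivated classes. Let $\mathcal R'$ be another such theory. By specialization and 3.6, it pairs rationally with $\mathcal R$. So $\mathcal R'\subset\mathcal R$ by 4.3, and equality follows from (R4).

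On the varieties in $\mathcal S_0$ that are defined over $\mathbb F$, the theory $\mathcal R$ contains the algebraic classes, and so coincides with them. Hence $\mathcal R$ satisfies (R3) and (R5).

Finally, any good theory on $\mathcal S_0$ restricts to the unique good theory over $\mathbb F$. By (R5), its classes specialize to algebraic classes. The argument of the first paragraph then shows that it equals $\mathcal R$. ∎

**Corollary 4.10.** *The motives based on $\mathcal S_v$, with rational Tate classes as correspondences, form a semisimple tannakian category over $\mathbb Q$. The Hodge standard conjecture holds for the rational Tate classes on abelian varieties over $k$.*

*Proof.* The Künneth projectors are Tate classes with algebraic specializations, so they lie in $\mathcal R$ by 4.3. As the product pairings are nondegenerate, the first statement follows from Milne 2009, 1.10. The second follows by specialization from the case of algebraic classes on abelian varieties over $\mathbb F$ (Milne 2026, 3.6). ∎

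### General closed fibres

*Proof of Theorem C.* Let $X$ be the geometric generic fibre, and choose $v$ centred at the fibre of abelian type. By 4.9, $\mathcal R^*(X^n)$ spans $\mathcal T_\ell^*(X^n)$ for all $n$.

Let $G$ be the arithmetic monodromy group of $H^*_\ell(X)$. It is reductive, because the geometric monodromy is semisimple and so is the Frobenius of one fibre. We use Serre's theorem on Frobenius tori (see Chin 2004, §5; D'Addezio 2020, §4). It says that, for a set of $t$ of density one, the Frobenius $\Phi_t$ generates a Zariski-dense subgroup of a maximal torus $T$ of $G$. The conjugacy class of such a $\Phi_t$ is closed in $\operatorname{End}H_\ell^*(X)$, and is isomorphic to $G/T$.

Let $x$ be a Tate class on $X_t^n$. It is fixed by $T$, so $g\Phi_tg^{-1}\mapsto gx$ is an equivariant map on this conjugacy class. Since $G$ is reductive, it extends to an equivariant polynomial map on $\operatorname{End}H_\ell^*(X)$ (compare Xiao and Zhu 2017). The homogeneous components of the extension are $G$-invariant tensors, and hence Tate classes on powers of $X$.

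Therefore $x$ is a $\mathbb Q_\ell$-linear combination of classes obtained by specializing rational Tate classes to $t$ and contracting them with copies of the graph of Frobenius. These classes are motivated. Since $\Phi_t$ is semisimple, Proposition 4.3 applies to $X_t^n$. ∎
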